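# Sharp $L^p$ error bounds for filtered back projection, and the logarithmic growth of the disc multiplier

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Ram-Lak, Shepp–Logan and Hamming filters and $4/3<p<4$, we show that the worst-case $L^p$ error of filtered back projection on compactly supported functions of Besov smoothness $\alpha$ has exact order $L^{-\alpha}(\log L)^{|1/p-1/2|}$, where $L$ is the bandwidth. The main step is to prove that the disc multiplier mollified at scale $1/R$ has $L^p$ multiplier norm comparable to $(\log R)^{|1/p-1/2|}$. The best previous upper bound, due to Carbery and Seeger, had four times this exponent.

## 1. Introduction

Write $\epsilon_p=|1/p-1/2|$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. Let $B_R\subset\mathbb R^2$ be the closed disc of radius $R$ about $0$. The operator with Fourier multiplier $m$ is $m(D)$, and $\|m\|_{M_p}$ is its norm on $L^p$.

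Let $\mathcal R$ be the Radon transform and let $\mathcal Bg(z)=\frac1\pi\int_0^\pi g(z\cdot(\cos\vartheta,\sin\vartheta),\vartheta)\,d\vartheta$. Filtered back projection (FBP) with even window $W$ and bandwidth $L$ sends data $g(s,\vartheta)$ to
$$T_Lg=\tfrac12\mathcal B\big(|D_s|\,W(D_s/L)g\big).$$
For exact data, the Fourier slice theorem gives $f_L:=T_L\mathcal Rf=W(|D|/L)f$.

### Previous results

Beckmann, Maass and Nickel [BMN] proved $\|f-f_L\|_p\lesssim L^{-\alpha}|f|_{B^\alpha_{p,q}}$ for $1\le p,q\le\infty$ and non-integer $\alpha>0$. They assume that the kernel of $W(|D|)$ is integrable and satisfies moment conditions. They bound the effect of $L^p$ noise of size $\delta$ by $CL\delta$, which gives the rate $\delta^{\alpha/(\alpha+1)}$.

Their hypotheses force $W$ to be continuous. This excludes the Ram-Lak, Shepp–Logan and standard Hamming windows, which jump at $\pm1$. For $p=2$ these windows were treated by Beckmann and Iske [BI].

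For $p\ne2$, a jump brings in the disc multiplier $S=\mathbf 1_{B_1}(D)$, which is unbounded on $L^p$ by Fefferman's theorem [F1]. Let $\mathfrak m_R$ be $\mathbf 1_{B_1}$ smoothly mollified in the radial variable at scale $1/R$. To my knowledge, the best known bounds for $4/3<p<4$ are
$$(\log R)^{\epsilon_p}\lesssim\|\mathfrak m_R\|_{M_p}\lesssim(\log R)^{4\epsilon_p}.\tag{1.1}$$
The lower bound comes from [F1] and Keich [Ke]. The upper bound is a 2026 result of Carbery and Seeger [CS], improving the exponent $5\epsilon_p$ that follows from Córdoba [Co]. They also prove that the norm is comparable to $\log R$ at $p=4/3$ and $p=4$. The exponent $4\epsilon_p$ had been obtained for the polygon multiplier in [ADHPR].

### New results

**Theorem 1.** Let $4/3<p<4$ and $1\le q\le\infty$. Let $W=\widetilde W\mathbf 1_{[-1,1]}$, where $\widetilde W\in C_c^\infty(\mathbb R)$ is real and even, $\widetilde W(1)\ne0$, and $\widetilde W(y)=1+O(|y|^r)$ at $0$ for an integer $r$. Let $0<\alpha<r$, and let $\mathcal F$ be the set of $f$ supported in $B_1$ with $\|f\|_{B^\alpha_{p,q}}\le1$. For all large $L$ and all $\delta\ge0$,
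$$\sup_{f\in\mathcal F}\|f-f_L\|_{L^p(\mathbb R^2)}\asymp\sup_{f\in\mathcal F}\|f-f_L\|_{L^p(B_1)}\asymp L^{-\alpha}(\log L)^{\epsilon_p},\tag{1.2}$$
$$\sup_{f\in\mathcal F,\ \|g-\mathcal Rf\|_p\le\delta}\|f-T_Lg\|_{L^p(B_1)}\asymp L^{-\alpha}(\log L)^{\epsilon_p}+L^{1/2+\epsilon_p}\delta.\tag{1.3}$$

This covers every $\alpha>0$ for Ram-Lak and $0<\alpha<2$ for Shepp–Logan and Hamming, integers included. With $a=\frac12+\epsilon_p<\frac34$, optimizing $L$ gives the rate $\delta^{\alpha/(\alpha+a)}(\log\frac1\delta)^{\epsilon_pa/(\alpha+a)}$. Estimate (1.2) fails at $p=4/3$ and $p=4$.

The noise term in (1.3) follows from classical mapping properties of $\mathcal R$. The substance is the upper bound in (1.2), which requires closing the gap in (1.1).

**Theorem 2.** Let $R\ge2$ and $m(\xi)=\omega(|\xi|)$, where $\omega$ is supported in $[1/2,2]$ and $|\omega^{(n)}(y)|\le C_n(R^{-1}+|1-y|)^{-n}$ for all $n\ge0$. Then
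$$\|m(D)f\|_4^4\lesssim\log R\,\|f\|_\infty^2\|f\|_2^2,\tag{1.4}$$
and $\|m\|_{M_p}\lesssim_p(\log R)^{\epsilon_p}$ for $4/3<p<4$. In particular,
$$\|\mathfrak m_R\|_{M_p}\asymp(\log R)^{|1/p-1/2|},\qquad 4/3<p<4.$$

### Method

Put $u=m(D)f$. We split $|u|^2=P+H$ in the manner of the high–low method [GMW], with $P$ a paraproduct. The $L^4$ geometry of [F2, Co] shows that $\|H\|_2^2$ is half of $\|u\|_4^4$, up to errors. We control the errors by the bilinear virial quantity $\|\partial_x|v|^2\|_2$ of [PV]. It then suffices to bound $P$.

We test $P$ against a weight and telescope a functional containing the square root of averages of that weight. Concavity absorbs the interactions between scales without logarithmic loss. This step draws on [CR] and on the Bellman function method [NTV]. What remains is a directional Carleson estimate in the spirit of [ADHPR].

The proof of (1.4) uses one non-elementary result.

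**Katz's theorem [Ka].** If $M_V$ is the maximal operator over centred segments with directions in a finite set $V$ in the plane, then $|\{M_Vg>\lambda\}|\lesssim\log(2+\#V)\lambda^{-2}\|g\|_2^2$.

## 2. Setup for Theorem 2

Fix an even $\beta\in C_c^\infty(-2,2)$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$. Write $z=(x,t)$ and $\xi=(\eta,\tau)$. Choose a smooth $h$ with $h(\eta)=-\sqrt{1-\eta^2}$ for $|\eta|\le1/2$, with $h''\ge1$ everywhere and $h''=1$ outside a compact set. Put
$$\sigma(\xi)=\tau-h(\eta).$$

**Reduction.** We may take $R$ large. Inequality (1.4) is invariant under dilations and rotations of $m$. After a dilation by $1+4/R$, the piece $\omega(y)\beta(R(1-y))$ is supported where $1-y\asymp1/R$. So we may assume that $\omega=0$ for $|1-y|\le1/R$.

Multipliers in a bounded subset of $C_c^\infty$ satisfy (1.4). By a partition of unity we may therefore assume, in the coordinates $(\eta,\sigma)$, that
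$$\operatorname{supp}m\subset\{|\eta|\le\tfrac14,\ 4^{1-J}\le|\sigma|\le10^{-2}\},\qquad|\partial_\eta^l\partial_\sigma^nm|\lesssim_{l,n}|\sigma|^{-n},$$
where $J\asymp\log R$ is an integer. Fix $f\in L^2$ with $\|f\|_\infty\le1$ and put
$$E=\|f\|_2^2,\qquad u=m(D)f,\qquad u_j=\beta(4^j\sigma(D))u.$$
Then $u_0=u$, and $u_j=0$ for $j\ge J$. We must prove $\|u\|_4^4\lesssim JE$.

**Caps.** A cap is a pair $\theta=(j,a)$ of real numbers with $j\ge-11$. It is *integral* if $j\ge0$ and $j,a\in\mathbb Z$. Put $\eta_\theta=2^{-j}a$, $\xi_\theta=(\eta_\theta,h(\eta_\theta))$, and
$$A_\theta(x,t)=\big(2^{-j}(x+h'(\eta_\theta)t),\,4^{-j}t\big),\qquad g_{[\theta]}(z)=8^{-j}g(A_\theta z).$$
The *$\theta$-coordinates* are $z'=A_\theta z$ and $\xi'=A_\theta^{-T}(\xi-\xi_\theta)$. In them,
$$\eta'=2^j\eta-a,\qquad\sigma':=4^j\sigma=\tau'-h_\theta(\eta'),\qquad\partial_{x'}=2^j\partial_x.$$
Here $h_\theta''\ge1$, and the functions $h_\theta$ are uniformly bounded in $C^\infty_{\rm loc}$.

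When working in $\theta$-coordinates we drop the primes and remove the modulation $e^{iz\cdot\xi_\theta}$ from pieces of $u$. Convolution with $g$ then means convolution with $g_{[\theta]}$ in the original variables. Norms and integrals over $z$ always refer to the original Lebesgue measure. This is harmless, since our local inequalities are homogeneous in the measure.

For $\gamma=(k,\mu)$ and $\theta=(j,a)$, write $\gamma\prec\theta$ if $k\ge j-2$ and $|\eta_\gamma-\eta_\theta|\le100\cdot2^{-j}$. Multiplying the matrices gives
$$\|A_\gamma A_\theta^{-1}\|\lesssim2^{j-k}\qquad(\gamma\prec\theta).\tag{2.1}$$
If also $k-j=O(1)$, the two coordinate systems are comparable.

**Multilinear notation.** Define
$$\Pi_q(v_1,v_2)(z)=(2\pi)^{-4}\iint q(\xi_1,\xi_2)\hat v_1(\xi_1)\overline{\hat v_2(\xi_2)}e^{iz\cdot(\xi_1-\xi_2)}d\xi_1d\xi_2,$$
$$\Lambda_v(q)=(2\pi)^{-6}\iiint q\,\hat v(\xi_1)\overline{\hat v(\xi_2)}\hat v(\xi_3)\overline{\hat v(\xi_4)}\,d\xi_1d\xi_2d\xi_3,\qquad\xi_4=\xi_1-\xi_2+\xi_3.$$
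Thus $\Lambda_v(1)=\|v\|_4^4$. Put $\sigma_i=\sigma(\xi_i)$, $X=\eta_1-\eta_2$ and $Y=\eta_1-\eta_4$. On the domain of $\Lambda_v$ we also have $X=\eta_4-\eta_3$, $Y=\eta_2-\eta_3$, and
$$\sigma_1-\sigma_2+\sigma_3-\sigma_4=-XY\mathfrak h,\qquad\mathfrak h=\int_0^1\!\!\int_0^1h''(\eta_1-yX-y'Y)\,dy\,dy'\ge1.\tag{2.2}$$
The same holds in $\theta$-coordinates, with $h_\theta$ in place of $h$.

A symbol is *$C^N$-bounded* if its $C^N$ norm on each bounded set is bounded uniformly in the parameters. Cutting off the symbol and applying Fourier inversion gives the following fact.

**(K)** On functions with spectrum in a fixed ball, a linear or multilinear operator with $C^N$-bounded symbol is a superposition of products of translates, with kernel $O(\langle y\rangle^{-N})$ in the translation parameters $y$.

**Splines.** Let $b\ge0$ be the square root of the 61-fold convolution power of $\mathbf 1_{[0,1]}$. It is positive on $(0,61)$, symmetric about $61/2$, and a multiple of $y^{30}$ on $[0,1]$. So $b\in C^{29}$. The refinement equation for B-splines reads
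$$b(y)^2=\sum_{n=0}^{61}\pi_nb(2y-n)^2,\qquad\pi_n=2^{-60}\binom{61}n,\qquad\sum_{\nu\in\mathbb Z}\pi_{\mu-2\nu}=1\quad(\mu\in\mathbb Z).$$
The functions $c_n(y)=\sqrt{\pi_n}\,b(2y-n)/b(y)$ are constant near each end of $(0,61)$. They extend by constants to $C^{29}(\mathbb R)$, and $\sum_nc_n^2=1$.

For arbitrary caps $(j,a)$ and integral caps $\theta=(j,\nu)$, set
$$V_{j,a}=\beta(2^jD_x-a)u_j,\qquad v_\theta=b(2^jD_x-\nu)u_j,\qquad d_\theta=4^j\sigma(D)v_\theta.$$
Sums over $\theta$ run over integral caps. Only finitely many $v_\theta$ are nonzero.

## 3. A Carleson estimate

For $0\le w\in L^2$, define
$$\Omega_\theta=1+(\langle\cdot\rangle^{-3})_{[\theta]}*w,\qquad\mathcal A_\theta=\int|d_\theta|^2\Omega_\theta^{3/2},\qquad\mathcal A=\sum_\theta\mathcal A_\theta.$$
In $\theta$-coordinates, translation by $y$ changes $\Omega_\theta$ and $\Omega_\theta-1$ by a factor at most $C\langle y\rangle^3$.

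**Lemma 3.** We have $\|4^j\sigma(D)V_{j,a}\|_\infty\lesssim1$ for all caps, and $\mathcal A\lesssim E+J\|w\|_2^2$.

*Proof.* Take $\varphi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. For integral $\gamma=(k,\mu)$ let
$$m_\gamma=m\cdot\big(\beta(4^k\sigma)-\beta(4^{k+1}\sigma)\big)\varphi(2^k\eta-\mu),\qquad f_\gamma=m_\gamma(D)f.$$
We keep only those $\gamma$ with $m_\gamma\ne0$. For these, $3\le k<J$ and $\xi_\gamma$ lies on the unit circle. In $\gamma$-coordinates the $m_\gamma$ form a bounded subset of $C_c^\infty$. Hence $\|f_\gamma\|_\infty\lesssim1$. Bounded overlap gives $\sum\|f_\gamma\|_2^2\lesssim E$.

*Step 1: reduction to the $f_\gamma$.* We have
$$d_\theta=\sum_{\gamma\prec\theta}4^{j-k}n_{\theta\gamma}(D)f_\gamma,\qquad n_{\theta\gamma}=4^k\sigma\,b(2^j\eta-\nu)\beta(4^j\sigma),$$
and $n_{\theta\gamma}$ is $C^{29}$-bounded in $\gamma$-coordinates. There are $O(2^{k-j})$ terms for each $k$, so $\sum_{\gamma\prec\theta}4^{j-k}\lesssim1$. The same expansion for $4^j\sigma(D)V_{j,a}$, together with (K), proves the first assertion.

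In $\gamma$-coordinates, the kernel defining $\Omega_\theta$ has mass $O(1)$, and by (2.1) it is $O(\min(8^{k-j},|z|^{-3}))$. Hence $\Omega_\theta\lesssim8^{k-j}\Omega_\gamma$ and $\langle\cdot\rangle^{-27}*\Omega_\theta\lesssim\Omega_\gamma$. Applying the first bound to a factor $\Omega_\theta^{1/2}$ and the second to the remaining factor gives
$$\langle\cdot\rangle^{-29}*\Omega_\theta^{3/2}\lesssim8^{(k-j)/2}\Omega_\gamma^{3/2}.$$
For given $\gamma$ and $j$ there are $O(1)$ caps $\theta\succ\gamma$. So Cauchy–Schwarz and (K) give
$$\mathcal A\lesssim\sum_\theta\sum_{\gamma\prec\theta}4^{j-k}8^{(k-j)/2}\int|f_\gamma|^2\Omega_\gamma^{3/2}\lesssim\sum_\gamma\int|f_\gamma|^2\Omega_\gamma^{3/2}.$$
Summing over dyadic $\lambda\ge1$, we see that it suffices to prove
$$\sum_\gamma\int_{\{\Omega_\gamma-1>\lambda\}}|f_\gamma|^2\lesssim J\lambda^{-2}\|w\|_2^2.\tag{3.1}$$

*Step 2: proof of (3.1).* Let $\ell_k(\xi)=4^k(1-|\xi|^2)$. Since $|\xi_\gamma|=1$, this is a quadratic polynomial in the $\gamma$-coordinate $\xi'$ with bounded coefficients. Also $|\ell_k|\asymp1$ on $\operatorname{supp}m_\gamma$.

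Cut the kernel of $m_\gamma/\ell_k$ by a smooth dyadic partition of unity in $|A_\gamma z|$, and apply the differential operator $\ell_k(D)$ to each piece. This gives $m_\gamma=\sum_{n\ge0}m_\gamma^n$, where the kernel of $m_\gamma^n$ is supported in $\{|A_\gamma z|\le2^{n+1}\}$ and
$$|m_\gamma^n|\lesssim2^{-10n}|\ell_k|\langle\xi'\rangle^{-10}\lesssim2^{-10n}|\ell_k|\langle\ell_k\rangle^{-2}\langle2^k\eta-\mu\rangle^{-1}.$$
Summing first in $\mu$ and then in $k$ yields $\sum_\gamma|m_\gamma^n|^2\lesssim2^{-20n}$.

Let $w^*=\sup_\gamma(\Omega_\gamma-1)$. Then $w^*\lesssim M_VM_{\{(1,0)\}}w$, where $V$ consists of the $O(2^J)$ directions $(-h'(\eta_\gamma),1)$. By Katz's theorem, the set $U_n=\{w^*>c8^{-n}\lambda\}$ has measure $O(64^nJ\lambda^{-2}\|w\|_2^2)$.

If the constant $c$ is small, then $m_\gamma^n(D)f=m_\gamma^n(D)(f\mathbf 1_{U_n})$ on $\{\Omega_\gamma-1>\lambda\}$. By Plancherel and $|f|\le1$, the square root of the left side of (3.1) is at most $C\sum_n2^{-10n}|U_n|^{1/2}$. This proves (3.1). ∎

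## 4. Reduction to a paraproduct

**Lemma 4.** Work in the coordinates of a cap. Let $v\in L^2$ have spectrum in a fixed ball, and put
$$d=\sigma(D)v,\qquad\mathsf e(v)=\|d\|_\infty\|v\|_2,\qquad\mathsf n(v)=\|\partial_x|v|^2\|_2.$$

(a) If $q$ is $C^{25}$-bounded, then $\|\partial_x\Pi_q(v,v)\|_2\lesssim\mathsf n+\mathsf e$.

(b) If $q$ is a combination of the monomials $\sigma_i\sigma_k$, $\sigma_iX$, $\sigma_iY$, $X^2Y$, $XY^2$ with $C^\infty$-bounded coefficients, then $|\Lambda_v(q)|\lesssim\mathsf e(\mathsf n+\mathsf e)$.

*Proof.* Let $M(y)=\|\partial_x(v\,\overline{v(\cdot+y)})\|_2$ and $M_*=\sup_y\langle y\rangle^{-1}M(y)<\infty$. For $C^\infty$-bounded $q$ we claim that
$$|\Lambda_v(\sigma_iXq\,e^{iy\cdot(\xi_3-\xi_2)})|\lesssim\langle y\rangle\mathsf eM_*,\qquad|\Lambda_v(\sigma_iYq)|\lesssim\mathsf eM_*.\tag{4.1}$$
To see this, expand $q$ by (K). The factor $\sigma_i$ replaces the $i$-th copy of $v$ by $d$. The factor $X$ acts as an $x$-derivative on either of the pairs $(1,2)$ and $(3,4)$, and we choose the pair not containing $i$. The product of the other pair has $L^2$ norm at most $\mathsf e$. Cauchy–Schwarz gives the first bound. For the second, use the pairs $(1,4)$ and $(2,3)$.

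Now $M(y)^2=\Lambda_v(X^2e^{iy\cdot(\xi_3-\xi_2)})$. The vector $\xi_3-\xi_2$ is a smooth combination of $Y,\sigma_2,\sigma_3$. By (2.2), $X^2(\xi_3-\xi_2)$ is therefore a smooth combination of the $\sigma_iX$. So (4.1) gives $|\nabla M^2(y)|\lesssim\langle y\rangle\mathsf eM_*$, and hence
$$M(y)^2\le\mathsf n^2+C\langle y\rangle^2\mathsf eM_*.$$
It follows that $M_*\lesssim\mathsf n+\mathsf e$. Together with (K), this proves (a).

For (b), (K) gives $|\Lambda_v(\sigma_i\sigma_kq)|\lesssim\mathsf e^2$ when $i\ne k$. By (2.2), the monomials $\sigma_i^2$, $X^2Y$ and $XY^2$ reduce to this case and to (4.1). ∎

Let $\psi(X)=\beta(X/2)-\beta(X)$, which is supported in $1\le|X|\le4$. Define the real functions
$$P=\sum_{j\ge0}\beta(2^jD_x)\big(|u_j|^2-|u_{j+1}|^2\big),\qquad H_j=\psi(2^jD_x)|u_j|^2,\qquad H=\sum_{j\ge1}H_j.$$
We have $H_0=0$, and summation by parts gives $|u|^2=P+H$. Put
$$\mathcal Z=\|P\|_2^2+JE<\infty.$$

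**Proposition 5.** We have $\|u\|_4^4\lesssim\mathcal Z$. Moreover, if the symbols $q_\theta$ are $C^{25}$-bounded in $\theta$-coordinates, then
$$\sum_{\theta=(j,\nu)}\|2^j\partial_x\Pi_{q_\theta}(v_\theta,v_\theta)\|_2^2\lesssim\mathcal Z.\tag{4.2}$$

*Proof.* Compute $\mathsf n(V_{j,a})$ and $\mathsf e(V_{j,a})$ in $(j,a)$-coordinates, and put
$$\mathcal N_j=\int_{\mathbb R}\mathsf n(V_{j,a})^2\,da,\qquad\mathcal N=\int_{-11}^\infty\mathcal N_j\,dj<\infty.$$
Lemma 3 and Plancherel give
$$\int\mathsf e(V_{j,a})^2\,da\lesssim E.\tag{4.3}$$

Consider smooth functions $q(X,Y,s)$ on $\mathbb R^2\times\mathbb R^4$ supported in $|X|,|Y|\le40$, $|s_i|\le8$. Write
$$\Lambda_j(q)=\Lambda_u\big(q(2^jX,2^jY,4^j\sigma_1,\dots,4^j\sigma_4)\big).$$
This vanishes for $j\ge J+1$. For $-11\le j\le0$ it is $O(\|u\|_4^4)$, by (K) and Hölder's inequality. Interchanging $\xi_2$ and $\xi_4$ shows that $\Lambda_j(q)=\Lambda_j(\tilde q)$, where $\tilde q(X,Y,s)=q(Y,X,s_1,s_4,s_3,s_2)$.

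*Step 1: negligible symbols.* Call $q$ *negligible* if
$$q(X,0,0)=q(0,Y,0)=0\ \text{ for all }X,Y,\qquad\nabla_sq(0)=0,\qquad\partial_X\partial_Yq(0)=0.$$
Then $q=XYg_0+\sum s_ig_i$ with smooth $g_0,\dots,g_4$ vanishing at the origin. So $q$ has the form required in Lemma 4(b).

Let $j\ge0$ and $j'\in[j-11,j-10]$. Insert $1=\int\varphi_0(2^{j'}\eta_1-a)\,da$ into $\Lambda_j(q)$, where $\varphi_0\in C_c^\infty(-\frac12,\frac12)$. For each $a$, the support conditions allow us to replace all four copies of $u$ by $V_{j',a}$. Lemma 4(b) and (4.3) give $|\Lambda_j(q)|\lesssim E+(E\mathcal N_{j'})^{1/2}$. Averaging over $j'$, we obtain for each fixed negligible $q$
$$\sum_{j\ge0}|\Lambda_j(q)|+\int_0^\infty|\Lambda_j(q)|\,dj\lesssim JE+(JE\mathcal N)^{1/2}.\tag{4.4}$$

*Step 2: a bound for $\mathcal N$.* We have $\mathcal N_j=\Lambda_j(q_1)$, where
$$q_1=X^2\Gamma(X,Y)\prod_i\beta(s_i),\qquad\Gamma(X,Y)=\int\beta(a)\beta(a-X)\beta(a-X-Y)\beta(a-Y)\,da.$$
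Since $\Gamma(\cdot,0)$ is even, the function $g(X)=\int_X^\infty y\,\Gamma(y,0)\,dy$ is smooth and supported in $[-4,4]$, with $g(0)>0$. Set
$$Q_2=\frac{g(X)g(Y)}{g(0)}\prod_i\beta(s_i),\qquad q_2=-(X\partial_X+Y\partial_Y+2s\cdot\nabla_s)Q_2.$$
For $s$ near $0$,
$$q_2=\big(X^2\Gamma(X,0)g(Y)+Y^2\Gamma(Y,0)g(X)\big)/g(0),$$
so $q_2-q_1-\tilde q_1$ is negligible. Also $\int_0^\infty\Lambda_j(q_2)\,dj=\Lambda_0(Q_2)/\ln2=O(\|u\|_4^4)$. Applying (4.4) and absorbing the square root gives
$$\mathcal N\lesssim\|u\|_4^4+JE.\tag{4.5}$$

*Step 3: the norm of $H$.* The functions $H_j$ and $H_k$ are orthogonal if $|j-k|\ge2$. Hence $\|H\|_2^2=\sum_{j\ge1}\Lambda_j(q_3)$, where
$$q_3=\beta(Y/20)\,\psi(X)\beta(s_1)\beta(s_2)\sum_{l=-1}^1\psi(2^lX)\beta(4^ls_3)\beta(4^ls_4).$$
The factor $\beta(Y/20)$ can be inserted because (2.2) forces $|Y|\le20$ on the support of the other factors.

Let $Q_4=\beta(X)\beta(Y)\prod_i\beta(s_i)$ and $q_4=Q_4(X/2,Y/2,s/4)-Q_4(X,Y,s)$. Telescoping gives
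$$\sum_{j\ge1}\Lambda_j(q_4)=\Lambda_0(Q_4)=\|u\|_4^4.$$
Both $q_3$ and $q_4$ vanish near the origin, and
$$q_3(X,0,0)=q_4(X,0,0)=\psi(X),\qquad q_3(0,Y,0)=0,\qquad q_4(0,Y,0)=\psi(Y).$$
Thus $q_4-q_3-\tilde q_3$ is negligible. By (4.4) and (4.5),
$$\big|\|u\|_4^4-2\|H\|_2^2\big|\lesssim JE+(JE)^{1/2}\|u\|_4^2.$$
Since $1/\sqrt2<3/4$, this implies $\|H\|_2\le\frac34\|u\|_4^2+C(JE)^{1/2}$. But $\|u\|_4^2\le\|P\|_2+\|H\|_2$. Hence $\|u\|_4^4\lesssim\mathcal Z$, and then $\mathcal N\lesssim\mathcal Z$ by (4.5).

*Step 4: proof of (4.2).* Let $\theta=(j,\nu)$, $j'\in[j-11,j-10]$ and $|a-2^{j'-j}\nu|\le\frac12$. Then $v_\theta$ is a $C^{29}$-bounded multiplier applied to $V_{j',a}$, and the two coordinate systems are comparable. By Lemma 4(a), the $\theta$-term in (4.2) is $O(\mathsf n(V_{j',a})^2+\mathsf e(V_{j',a})^2)$.

Integrate over these $(j',a)$ and sum over $\theta$. Each $(j',a)$ occurs $O(1)$ times, so the sum is $O(\mathcal N+JE)=O(\mathcal Z)$. ∎

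## 5. A weighted estimate for the paraproduct

**Proposition 6.** For $0\le w\in L^2$ and $\mathcal A$ as in Section 3,
$$\Big|\int Pw\Big|\lesssim\mathcal A+\mathcal A^{1/2}\|w\|_2^{1/2}\mathcal Z^{1/4}.$$

*Proof.*

*Step 1: averaging kernels.* Let $\kappa=c\langle z\rangle^{-30}$ have integral $1$. Define even probability densities by
$$K_{0,\nu}=\kappa_{[0,\nu]},\qquad K_{j+1,\mu}=\sum_\nu\pi_{\mu-2\nu}\,\kappa_{[j,\nu]}*K_{j,\nu}.\tag{5.1}$$
We claim that in $\theta$-coordinates, $K=K_\theta$ satisfies
$$K+\kappa*K\lesssim\langle z\rangle^{-3},\qquad\|\hat K\|_{C^{27}}\lesssim1,\qquad e^{-C|\zeta|^2}\le\hat K(\zeta)\lesssim\langle\zeta\rangle^{-10}.\tag{5.2}$$

For $j=0$ we have $K=\kappa$. For $j\ge1$, $K_\theta$ is a convex combination of convolutions
$$\kappa_{[\theta_0]}*\kappa_{[\theta_0]}*\kappa_{[\theta_1]}*\dots*\kappa_{[\theta_{j-1}]},$$
where $\theta_i$ has level $i$ and $\theta\prec\theta_i$. By (2.1) and Minkowski's inequality, these convolutions and their partial products have bounded moments of order 27 in $\theta$-coordinates. The last factor is $\kappa$ in a comparable coordinate system. These two facts give all the upper bounds in (5.2).

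For the lower bound, the formula $\langle z\rangle^{-30}=\frac1{14!}\int_0^\infty y^{14}e^{-y}e^{-y|z|^2}dy$ shows that $\kappa$, and hence $K$, is a mixture of centred Gaussians. Jensen's inequality then gives $\hat K(\zeta)\ge\exp(-\frac12\int(\zeta\cdot z)^2K)$.

Put $\rho_\theta=(1+K_\theta*w)^{1/2}$. We claim that
$$\sum_\theta\|2^j\partial_x\rho_\theta\|_2^2\le\sum_\theta\|2^j\partial_xK_\theta*w\|_2^2\lesssim\|w\|_2^2.\tag{5.3}$$
The first inequality holds because $\rho_\theta\ge1$. For the second, fix $\zeta$ with $\zeta_1\ne0$ and put $y_j=2^j|\zeta_1|$. We have
$$A_{j,\nu}^{-T}\zeta=\big(2^j\zeta_1,\ 4^j(\zeta_2-h'(2^{-j}\nu)\zeta_1)\big).$$
As $\nu$ varies, the second coordinates are $y_j$-separated, because $h''\ge1$. By (5.2),
$$\sum_{j,\nu}y_j^2|\hat K_{j,\nu}(\zeta)|^2\lesssim\sum_jy_j^2\langle y_j\rangle^{-10}(1+y_j^{-1})\lesssim1.$$
Plancherel's theorem gives (5.3).

*Step 2: the gain from concavity.* Work in $\theta$-coordinates and omit the index $\theta$. Define
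$$\mathsf V=\kappa*\rho^2-(\kappa*\rho)^2=\min_{\lambda\in\mathbb R}\kappa*(\rho-\lambda)^2,\qquad G=\mathsf V\,\Omega^{-1/2}.$$
By (5.2), $\rho^2+\kappa*\rho^2\lesssim\Omega$. The formula as a minimum gives $\mathsf V(z+y)\lesssim\langle y\rangle^{30}\mathsf V(z)$. Hence, with an absolute constant $c_*>0$,
$$(\kappa*\rho^2)^{1/2}\ge\kappa*\rho+c_*G,\qquad G\lesssim\Omega^{1/2},\qquad G(z+y)\lesssim\langle y\rangle^{32}G(z).\tag{5.4}$$
If $\phi$ is a fixed Schwartz function of mean zero, then
$$|\phi*\rho|+|\phi*\rho^2|\lesssim\mathsf V^{1/2}\Omega^{1/2}=G^{1/2}\Omega^{3/4}.\tag{5.5}$$
To see this at a point $z$, subtract the constant $\kappa*\rho(z)$ from $\rho$, and its square from $\rho^2$. Then use $|\phi|\lesssim\kappa$ and Cauchy–Schwarz.

Put $\mathcal G_\theta=\int|v_\theta|^2G_\theta$ and $\mathcal G=\sum\mathcal G_\theta$. These are finite, since all the weights are bounded functions.

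*Step 3: symbols vanishing to second order.* Continue in $\theta$-coordinates, with $v=v_\theta$ and $d=d_\theta$. Let $F(\xi_1,\xi_2)$ be $C^{27}$-bounded, and suppose that $F$ and $\nabla F$ vanish on $\{X=\sigma_1=\sigma_2=0\}$.

Taylor's formula writes $F$ as a quadratic form in $(X,\sigma_1,\sigma_2)$ with $C^{25}$-bounded coefficients. The difference $\sigma_1-\sigma_2$ is a smooth combination of the components of $\xi_1-\xi_2$. Using $\sigma_1^2=\sigma_1\sigma_2+\sigma_1(\sigma_1-\sigma_2)$ and its analogue for $\sigma_2^2$, we get
$$\Pi_F(v,v)=\partial_x^2\Pi_q(v,v)+\Xi,\qquad\Xi=\Pi(d,d)+\operatorname{div}\big(\Pi(d,v)+\Pi(v,d)\big).\tag{5.6}$$
All symbols here are $C^{25}$-bounded, and those under the divergence are vector valued. If $F$ vanishes whenever $|\sigma_1|,|\sigma_2|\le1/4$, we expand in $(\sigma_1,\sigma_2)$ only, and then $q=0$.

For $\varrho=\rho$ and for $\varrho=\rho^2-1$, we claim that
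$$\Big|\int\varrho\,\Xi\Big|\lesssim\mathcal A_\theta+(\mathcal A_\theta\mathcal G_\theta)^{1/2}.\tag{5.7}$$
The term $\Pi(d,d)$ contributes $O(\mathcal A_\theta)$, by (K) and $|\varrho|\lesssim\Omega$.

The other terms have spectrum in a fixed ball. Each derivative can therefore be replaced by convolution with a Schwartz function of mean zero, and moved onto $\varrho$. By (5.5) and (K), these terms contribute at most a constant times
$$\int_{\mathbb R^4}\langle y\rangle^{-25}\int G(z)^{1/2}\Omega(z)^{3/4}|d(z+y_1)|\,|v(z+y_2)|\,dz\,dy.$$
The inner integral is $O(\langle y\rangle^{16+9/4}(\mathcal A_\theta\mathcal G_\theta)^{1/2})$. Since $25-16-9/4>4$, (5.7) follows.

*Step 4: telescoping.* In $\theta$-coordinates put
$$v^n=c_n(D_x)\beta(4\sigma(D))v,\qquad\mathsf E_\theta=\sum_n|v^n|^2.$$
The definition of $c_n$ gives $\mathsf E_{j,\nu}=\sum_\mu\pi_{\mu-2\nu}|v_{j+1,\mu}|^2$. By (5.1), concavity of the square root, and (5.4),
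$$\rho_{j+1,\mu}\ge\sum_\nu\pi_{\mu-2\nu}\big(\kappa_{[j,\nu]}*\rho_{j,\nu}+c_*G_{j,\nu}\big).$$
Multiply by $|v_{j+1,\mu}|^2$, sum over $\mu$ and integrate. With $I_j=\sum_\nu\int|v_{j,\nu}|^2\rho_{j,\nu}$, this gives
$$c_*\sum_\nu\int\mathsf E_{j,\nu}G_{j,\nu}\le I_{j+1}-I_j+\sum_\nu\int\rho_{j,\nu}\big(|v_{j,\nu}|^2-\kappa_{[j,\nu]}*\mathsf E_{j,\nu}\big).\tag{5.8}$$

In $\theta$-coordinates, the last bracket is $\Pi_F(v,v)$ with
$$F=1-\hat\kappa(\xi_1-\xi_2)\beta(4\sigma_1)\beta(4\sigma_2)\sum_nc_n(\eta_1)c_n(\eta_2).$$
This symbol is nonnegative and vanishes on $\{X=\sigma_1=\sigma_2=0\}$. Its gradient therefore vanishes there too, so Step 3 applies.

Sum (5.8) over $0\le j<J$, using $I_0\ge0$ and $I_J=0$. In the term $\partial_x^2\Pi_q$ of (5.6), integrate by parts once and use (5.3) and (4.2). For $\Xi$, use (5.7). We obtain
$$\sum_\theta\int\mathsf E_\theta G_\theta\lesssim\mathcal A+(\mathcal A\mathcal G)^{1/2}+\|w\|_2\mathcal Z^{1/2}.$$

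With the smooth function $a(s)=(1-\beta(4s))/s$, we have
$$v=\sum_nc_n(D_x)v^n+a(\sigma(D))d.$$
By (K), these operators act by kernels of size $O(\langle y\rangle^{-29})$, so by (5.4) they are bounded on $L^2(G)$. As $G\lesssim\Omega^{3/2}$, it follows that $\mathcal G_\theta\lesssim\int\mathsf E_\theta G_\theta+\mathcal A_\theta$. Absorbing $(\mathcal A\mathcal G)^{1/2}$, we conclude that
$$\mathcal G\lesssim\mathcal A+\|w\|_2\mathcal Z^{1/2}.\tag{5.9}$$

*Step 5: pairing with $P$.* The function $\Sigma(\eta_1,\eta_2)=\sum_{\nu\in\mathbb Z}b(\eta_1-\nu)b(\eta_2-\nu)$ is invariant under simultaneous integer shifts, and $\Sigma\gtrsim1$ for $|\eta_1-\eta_2|\le2$. In $\theta$-coordinates define
$$F_\theta=\frac{\beta(X)\big(1-\beta(4\sigma_1)\beta(4\sigma_2)\big)}{\Sigma(\eta_1,\eta_2)\,\hat K_\theta(\xi_1-\xi_2)}.$$
By (5.2) this symbol is $C^{27}$-bounded, and it vanishes for $|\sigma_1|,|\sigma_2|\le1/4$. Comparing symbols shows that
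$$\sum_\nu K_{j,\nu}*\Pi_{F_{j,\nu}}(v_{j,\nu},v_{j,\nu})=\beta(2^jD_x)\big(|u_j|^2-|u_{j+1}|^2\big).$$
Consequently,
$$\int Pw=\sum_\theta\int(\rho_\theta^2-1)\,\Pi_{F_\theta}(v_\theta,v_\theta).$$
Step 3 applies with $q=0$ and bounds this by $C(\mathcal A+(\mathcal A\mathcal G)^{1/2})$. Inserting (5.9) finishes the proof. ∎

## 6. Proof of Theorem 2

Let $P_\pm$ be the positive and negative parts of $P$, and let $M\ge1$. Take $w=P_\pm/(MJ)$. Lemma 3 gives
$$MJ\mathcal A\lesssim\mathcal Y:=MJE+\mathcal Z/M.$$
By Proposition 6,
$$\|P_\pm\|_2^2=MJ\Big|\int Pw\Big|\lesssim\mathcal Y+(\mathcal Y\mathcal Z)^{1/2}.$$
Thus $\mathcal Z\lesssim\mathcal Y+(\mathcal Y\mathcal Z)^{1/2}$. It follows that $\mathcal Z\le C(MJE+\mathcal Z/M)$, with $C\ge1$ independent of $M$. Choosing $M=2C$ gives $\mathcal Z\lesssim JE$, and Proposition 5 yields (1.4).

By (1.4), $m(D)$ has restricted type $(4,4)$ with constant $O((\log R)^{1/4})$. It is bounded on $L^2$ uniformly in $R$. Real interpolation gives $\|m\|_{M_p}\lesssim_p(\log R)^{1/2-1/p}$ for $2<p<4$, and duality covers $4/3<p<2$.

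Finally, $\mathfrak m_R$ differs from such a multiplier by a fixed $C_c^\infty$ function, and its lower bound is in (1.1). ∎

## 7. The disc multiplier on compactly supported functions

Let $N_p(R)=\|\mathbf 1_{B_R}S\mathbf 1_{B_R}\|_{L^p\to L^p}$.

**Lemma 7.** For $4/3<p<4$ and $R\ge2$,
$$c(\log R)^{\epsilon_p}-C\le N_p(R)\le\|S\mathbf 1_{B_R}\|_{L^p\to L^p}\lesssim(\log R)^{\epsilon_p}.$$

*Proof.* Take a radial $\phi\in C_c^\infty$ equal to $1$ on $B_2$, and put $\Phi_R=(2\pi)^{-2}R^2\hat\phi(R\,\cdot)$. In the definition of $N_p(R)$ we may multiply the kernel of $S$ by $\phi(\cdot/R)$. This replaces the multiplier by $\mathbf 1_{B_1}*\Phi_R$.

The new multiplier is radial, bounded and rapidly decreasing. Its derivatives of order $n\ge1$ are $O(R^n\langle R(1-|\xi|)\rangle^{-N})$ for every $N$. It is thus a multiplier as in Theorem 2 plus a function bounded in the Schwartz class. Hence $N_p(R)\lesssim(\log R)^{\epsilon_p}$.

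Next let $g\in L^2$ be supported in $B_R$, and let $R_n=2^nR$. For $|z|>R_n$, the mean of $|e^{iz\cdot\zeta}-1|^2$ over $|\zeta|\le1/R_n$ is bounded below. So Plancherel gives
$$\|Sg\|_{L^2(|z|>R_n)}\lesssim\sup_{|\zeta|\le1/R_n}\|\widehat{Sg}(\cdot+\zeta)-\widehat{Sg}\|_2\lesssim2^{-n}\|g\|_2+\|\hat g\|_{L^2(||\xi|-1|\le1/R_n)}.$$
Since $\hat g=\Phi_R*\hat g$, we have $|\hat g|^2\lesssim|\Phi_R|*|\hat g|^2$. The last term is therefore $O(2^{-n/2}\|g\|_2)$.

Interpolate this with the bound for $N_{p_1}(R_{n+1})$, where $p_1\in(4/3,4)$ lies on the same side of $2$ as $p$ and further from it. For some $c_p>0$,
$$\|\mathbf 1_{\{R_n<|z|\le R_{n+1}\}}S\mathbf 1_{B_R}\|_{L^p\to L^p}\lesssim2^{-c_pn}(n+\log R)^{\epsilon_p}.$$
Summing over $n\ge0$ proves the upper bound.

For the lower bound we use the following known result [BCRS, Lemma 2.3], also recorded in [CS, §1]. If $0\le\chi_0\in C_c^\infty(-1,1)$ is nonzero, then
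$$\|\chi_0(2^j(1-|\xi|^2))\|_{M_p}\gtrsim j^{\epsilon_p}.$$
This multiplier is an integral of the functions $\mathbf 1_{B_y}$, $\frac12\le y\le2$, against a measure of bounded total variation. Its kernel is $O((2^{-j}|z|)^{-5})$, and so has $L^1$ norm $O(1)$ outside $B_{4^j}$. Tiling the plane by squares of side $4^j$ bounds its $M_p$ norm by $C(1+N_p(C4^j))$. Since $N_p$ is nondecreasing, the lower bound follows. ∎

## 8. Proof of Theorem 1

In the approximation estimates we regard $W$ and $\widetilde W$ as radial functions on $\mathbb R^2$. Since $\widetilde W$ is even, its radial extension is smooth.

**Upper bound in (1.2).** With $\chi(\xi)=\beta(4|\xi|)$, write
$$1-W=a_1-\mathbf 1_{B_1}a_2,\qquad a_1=1-\chi\widetilde W,\qquad a_2=(1-\chi)\widetilde W.$$
Each $a_i$ is a constant plus a $C_c^\infty$ function, and is $O(|\xi|^r)$ at $0$. For the inhomogeneous Littlewood–Paley pieces $\Delta_nf$ of $f\in\mathcal F$, this gives
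$$\|a_i(D/L)\Delta_nf\|_p\lesssim\min\big(1,(2^n/L)^r\big)2^{-n\alpha}.$$
As $0<\alpha<r$, summing yields $\|a_i(D/L)f\|_p\lesssim L^{-\alpha}$.

Put $g=a_2(D/L)f$. Since $f$ is supported in $B_1$ and $a_2$ has a Schwartz kernel,
$$\|g\|_{L^p(|z|>2^n)}\lesssim(2^nL)^{-\alpha-1}\qquad(n\ge1).$$
Apply Lemma 7, rescaled by $L$, to $g\mathbf 1_{B_2}$ and to each $g\mathbf 1_{\{2^n<|z|\le2^{n+1}\}}$, and sum. We get $\|\mathbf 1_{B_1}(D/L)g\|_p\lesssim L^{-\alpha}(\log L)^{\epsilon_p}$, as required.

**Lower bound in (1.2).** Since $\widetilde W(1)\ne0$, there is a real radial $\varphi\in C_c^\infty$, supported in $B_1$, with $\hat\varphi\widetilde W=1$ on the unit circle. Then $\hat\varphi W-\mathbf 1_{B_1}$ is $(1-|\xi|^2)_+$ times a $C_c^\infty$ function. Its kernel is $O(\langle z\rangle^{-5/2})$, hence integrable.

Let $p\ne2$. Choose a real $g$ supported in $B_{L/2}$ with $\|g\|_p=1$ and $\|Sg\|_{L^p(B_{L/2})}\gtrsim N_p(L/2)$. The function $F=\varphi*g$ is supported in $B_L$, and each of its derivatives has $L^p$ norm $O(1)$. For large $L$, Lemma 7 gives
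$$\|F-W(D)F\|_{L^p(B_L)}\ge cN_p(L/2)-C\gtrsim(\log L)^{\epsilon_p}.$$
For $p=2$ take $F=\varphi$. It is not band-limited, so the left side is bounded below for large $L$.

Now let $f=cL^{2/p-\alpha}F(L\,\cdot)$. Its $L^p$ Sobolev norm of order $n$ is $O(cL^{n-\alpha})$ for each $n\ge0$. Interpolation gives $\|f\|_{B^\alpha_{p,1}}\lesssim c$, so $f\in\mathcal F$ when $c$ is small. Rescaling gives $\|f-f_L\|_{L^p(B_1)}\gtrsim L^{-\alpha}(\log L)^{\epsilon_p}$.

**Proof of (1.3).** In the supremum we may take either $g=\mathcal Rf$ or $f=0$. By (1.2) and linearity, it therefore suffices to show that
$$\|T_L\|_{L^p\to L^p(B_1)}\asymp L^{1/2+\epsilon_p}.$$

The operator $\mathcal B:L^p\to L^p(B_1)$ is bounded for $p=1$ and $p=\infty$. Its adjoint $\pi^{-1}\mathcal R$ gains half a derivative in $s$ on $L^2(B_1)$ [Na, §II.5]. By interpolation, $\mathcal B$ composed with the $n$-th Littlewood–Paley projection in $s$ has $L^p\to L^p(B_1)$ norm $O(2^{-n(1/2-\epsilon_p)})$.

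The $n$-th Littlewood–Paley piece of the symbol $|y|W(y/L)$ has total variation $O(2^n)$. By M. Riesz's theorem, its multiplier norm on $L^p(\mathbb R)$ is $O(2^n)$. It vanishes for $2^n>CL$. Summing over $n$ gives the upper bound.

For the lower bound, choose a nonzero real even Schwartz function $\phi$ with $\hat\phi\ge0$ supported in a compact subset of $\{0<|y|<1:W(y)>0\}$. Then $\phi_1=|D|W(D)\phi$ is continuous and $\phi_1(0)>0$. The filter sends $\phi(Ls)$ to $L\phi_1(Ls)$. Let $c>0$ be small.

- If $p\ge2$, take $g=\phi(Ls)$. Then $\|g\|_p\asymp L^{-1/p}$ and $T_Lg\gtrsim L$ on $B_{c/L}$. The ratio of norms is $\gtrsim L^{1-1/p}$.
- If $p\le2$, take $g=\phi(Ls)\mathbf 1_{\{\vartheta\le c/L\}}$. Then $\|g\|_p\asymp L^{-2/p}$ and $T_Lg\gtrsim1$ on $B_1\cap\{|x|\le c/L\}$. The ratio of norms is $\gtrsim L^{1/p}$.

In both cases the exponent is $1/2+\epsilon_p$. ∎

**Remark (endpoints).** The lower-bound argument of Lemma 7 also applies to $\mathfrak m_R$. By [CS, Theorem 1.1], it gives $N_p(R)\gtrsim\log R$ for $p\in\{4/3,4\}$ and large $R$. The construction above then gives an error $\gtrsim L^{-\alpha}\log L$, so (1.2) does not extend to these exponents.

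**Remark (continuous windows).** If $\widetilde W(1)=0$, as for the cosine window, then $\mathbf 1_{B_1}a_2$ has an integrable kernel and vanishes near $0$. The classical Littlewood–Paley argument above then gives $O(L^{-\alpha})$ for all $1\le p\le\infty$. The logarithm in Theorem 1 is thus caused by the jump.
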